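\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\hus}{\mathcal{H}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Imp}{Im}
\DeclareMathOperator{\Rep}{Re}

\begin{document}

\title[Nodal intersections on negatively curved surfaces]{Nodal intersections and complex zeros of eigenfunctions on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

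\begin{abstract}
Let $M$ be a closed, real analytic surface with Anosov geodesic flow. We prove that, apart from finitely many closed geodesics, every analytic arc $H \subset M$ meets the nodal set of every eigenfunction of large frequency $\lambda$ in $O(\lambda)$ points. In particular, only these closed geodesics can lie in the nodal sets of eigenfunctions of arbitrarily large frequency. This is the negatively curved counterpart of a theorem of Bourgain and Rudnick for the flat torus. In constant curvature the exceptions are exactly the axes of reflection symmetries, possibly hidden ones. If $H$ is not a geodesic, we also find the limit distribution of the complex zeros on the complexification of $H$ in the Grauert tube. No subsequence of eigenfunctions is discarded.
\end{abstract}

\maketitle

\tableofcontents

\section{Statement of main results}

Let $(M,g)$ be a closed, connected Riemannian manifold of dimension $m$, and consider real eigenfunctions of the positive Laplacian,
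\[
\Delta \varphi_\lambda = \lambda^2 \varphi_\lambda, \qquad \norm{\varphi_\lambda}_{L^2(M)} = 1 .
\]
Surfaces are taken to be oriented. When $g$ is real analytic, all eigenfunctions have holomorphic extensions $\varphi_\lambda^\CC$ to a fixed Grauert tube $M_{\tau_0} = \{\sqrt\rho < \tau_0\}$. One of the main reasons for studying these extensions is that their zeros can be counted by Jensen's formula. To count the zeros on a curve, however, one has to know that $\varphi_\lambda$ is not too small there. The required condition was singled out by Toth and Zelditch \cite{TZ09,TZ21}.

\begin{Def}
An \emph{analytic arc} $H$ of length $|H|>0$ is a real analytic, unit speed curve $[0,|H|] \to M$. It is \emph{good} if there are constants $C$ and $\lambda_0$ such that
\[
\norm{\varphi_\lambda}_{L^2(H)} \ge e^{-C\lambda} \quad \text{for every eigenfunction with } \lambda \ge \lambda_0 .
\]
We write $N(\varphi_\lambda,H)$ for the number of zeros of $\varphi_\lambda$ along $H$.
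\end{Def}

Goodness fails in the strongest way if $H$ lies in the nodal sets of eigenfunctions of arbitrarily large frequency. Bourgain and Rudnick \cite{BR11} asked when this can happen. It does happen on the axis of an isometric reflection, and the reflection need not be defined on $M$ itself. We call a geodesic on a hyperbolic surface $\Gamma \backslash \mathbb{H}^2$ a \emph{mirror} if $\Gamma$ and the reflection in one of its lifts generate a discrete group.

\begin{Th}[Nodal intersections]\label{thm:main}
Let $(M,g)$ be a closed, real analytic surface with Anosov geodesic flow, for instance one of negative curvature. There is a finite, possibly empty, set $\ecal$ of closed geodesics with the following property. Every analytic arc $H$ that is not contained in a member of $\ecal$ is good, and
\[
N(\varphi_\lambda,H) \le C_H \lambda \quad \text{for every eigenfunction with } \lambda \ge \lambda_H .
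\]
If the curvature is constant, one may take $\ecal$ to be the set of mirrors, and each mirror lies in the nodal sets of eigenfunctions of arbitrarily large frequency.
\end{Th}

The common zero set of a sequence of eigenfunctions with $\lambda_j \to \infty$ is a compact analytic set, hence a finite union of points and open analytic arcs. By Theorem~\ref{thm:main}, it consists of finitely many points and some members of $\ecal$.

Theorem~\ref{thm:main} rests on two results with different proofs. The first treats arcs that are not geodesics. It holds in every dimension and gives a limit law. We say that a sequence $\varphi_j = \varphi_{\lambda_j}$ with $\lambda_j \to \infty$ has \emph{full support} if every semiclassical measure of every subsequence has support $S^*M$. On an Anosov surface all sequences have full support, by the theorems of Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite{DJN}.

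\begin{Th}[Complex zeros on curved hypersurfaces]\label{thm:curved}
Let $(M,g)$ be real analytic of dimension $m \ge 2$, and let $\varphi_j$ have full support. Let $\iota \colon \Omega \to M_{\tau_0}$ be a holomorphic immersion of a connected open set $\Omega \subset \CC^{m-1}$. Assume that $\iota$ maps $\Omega \cap \R^{m-1}$ to a hypersurface $H \subset M$ whose second fundamental form does not vanish identically. Then
\begin{equation}\label{eqn:limit}
\frac{1}{\lambda_j} \log |\varphi_j^\CC \circ \iota| \to \sqrt\rho \circ \iota, \qquad
\frac{1}{\lambda_j} [\varphi_j^\CC \circ \iota = 0] \to \frac{i}{\pi} \partial \bar\partial (\sqrt\rho \circ \iota),
\end{equation}
in $L^1_{\mathrm{loc}}(\Omega)$ and as currents, respectively. The $L^2$ norm of $\varphi_j$ on any nonempty open subset of $H$ is at least $e^{-o(\lambda_j)}$.

In particular, if $H$ is an analytic arc on an analytic Anosov surface and $H$ is not a geodesic, then for all eigenfunctions
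\begin{equation}\label{eqn:count}
N(\varphi_\lambda,H) \le \Big( \frac{|H|}{\pi} + o(1) \Big) \lambda \quad \text{as } \lambda \to \infty .
\end{equation}
\end{Th}

In higher dimensions the hypothesis holds for quantum ergodic sequences. By Kim--Miller \cite{KM}, it also holds for all sequences on a compact hyperbolic manifold with no proper compact immersed totally geodesic submanifold of dimension at least two.

The second result treats geodesics and does not need analyticity.

\begin{Th}[Restriction to long geodesic segments]\label{thm:geodesic}
Let $(M,g)$ be a closed $C^\infty$ surface with Anosov geodesic flow. There is $\ell_0>0$ such that, if a geodesic segment $\gamma$ of length $\ell_0$ does not lie on a closed geodesic of length at most $\ell_0$, then
\[
\norm{\varphi_\lambda}_{L^2(\gamma)} \ge \lambda^{-1} \quad \text{for every eigenfunction with } \lambda \ge \lambda_\gamma .
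\]
\end{Th}

\begin{Rem}
Two questions are left open. In variable curvature we do not decide whether a closed geodesic that fails to be good must come from an isometric reflection of the universal cover. We also do not prove the limit law \eqref{eqn:limit} on geodesics.
\end{Rem}

\subsection{Comparison to the flat torus}

On the standard two-torus, Bourgain and Rudnick proved that only segments of closed geodesics lie in nodal sets of arbitrarily large frequency \cite{BR11}. For analytic curves of nonvanishing curvature they obtained $O(\lambda)$ nodal intersections and a uniform lower bound for the $L^2$ restriction \cite{BR12}. That lower bound is stronger than ours. Their proofs use the spacing of lattice points on circles, which has no counterpart in negative curvature.

Our starting point is instead the local picture given by Chang and Rabinowitz \cite{CR}. They showed that the smoothed spectral projection kernel of the complexified eigenfunctions has the Szeg\H{o} kernel of the reduced Heisenberg group as its scaling limit. Informally, $\varphi_\lambda^\CC$ is a single plane wave along the complexified geodesic, multiplied by a Bargmann--Fock function of the $m-1$ transverse variables. A complex hypersurface transverse to the complexified geodesic should therefore see the whole function. On a real curve, in contrast, two waves arrive with each tangential frequency and they may cancel. Proposition~\ref{prop:hole} proves a form of this principle at the exponential scale, by an argument that does not use the asymptotics of \cite{CR}.

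The complexification of a geodesic is nowhere transverse in this sense, and there the cancellation has to be excluded directly. We show that it would make $\varphi_\lambda$ almost invariant under so many canonical transformations that its Husimi function on a Poincar\'e section would be nearly constant at the scale $\lambda^{-1/2}$. A nonzero Bargmann--Fock function cannot behave in this way.

\subsection{Related results on restrictions of eigenfunctions}

Zelditch \cite{Z07} found the limit distribution of the complex zeros in the whole tube for quantum ergodic sequences. In \cite{Z14} he studied complex zeros along certain geodesics of ergodic surfaces, again along subsequences of density one. That goodness implies $O(\lambda)$ nodal intersections is due to Toth and Zelditch \cite{TZ09,TZ21}. In \cite{TZ21} they proved goodness along a subsequence of density one under a geometric control condition, and so gave a partial answer to the question of Bourgain and Rudnick. The reflection across $H$ that we use in Section~\ref{sec:proofgeodesic} is the obstruction identified in their work.

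El-Hajj and Toth \cite{ET} proved goodness of strictly convex closed analytic curves in planar domains for quantum ergodic sequences, also by passing to the complexified curve. This is the closest precursor of Theorem~\ref{thm:curved}.

For all eigenfunctions in negative curvature, the earlier results known to us concern special curves or the full Cauchy data. Jung \cite{Jung} treated geodesic circles and closed horocycles on hyperbolic surfaces. Ghosh, Reznikov and Sarnak \cite{GRS} treated closed horocycles and symmetry axes for Hecke--Maass forms on the modular surface. Galkowski and Zelditch \cite{GZ} deduced from \cite{DJN} a uniform lower bound for the sum of the norms of the Dirichlet and the normalized Neumann data on a curve. Their bound holds on mirrors too, so it does not control the Dirichlet data alone.

\section{Analysis on Grauert tubes and on Poincar\'e sections}

This section collects the known facts that we use. Throughout, $h = \lambda^{-1}$, and we often omit the index of a sequence.

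\subsection{Complexified eigenfunctions}

Let $g$ be real analytic and let $r^2_\CC$ be the holomorphic extension of the squared distance. The tube function \cite{GS,LS} is the square root of the real analytic function $\rho(z) = -\frac14 r_\CC^2(z,\bar z)$. In holomorphic coordinates put
\[
p(z,\zeta) = g^{kl}(z)\zeta_k\zeta_l + 1 .
\]
Continuing the identity $|\nabla_x r^2|^2 = 4r^2$ analytically gives
\begin{equation}\label{eqn:eikonal}
p\big(z, 2\partial\sqrt\rho(z)\big) = 0 \quad \text{on } M_{\tau_0} \setminus M .
\end{equation}

We take $\tau_0$ small enough for Boutet de Monvel's theorem on the Poisson wave operator \cite{Boutet} to hold. It has the following two consequences \cite{Z07,Z12}. For $0<\tau<\tau_0$,
\begin{equation}\label{eqn:growth}
\sup_{M_\tau} |\varphi_\lambda^\CC| \le C_\tau (1+\lambda)^{C} e^{\tau\lambda} .
\end{equation}
For $\chi \in C^\infty(\partial M_\tau)$,
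\begin{equation}\label{eqn:husimi}
\lambda^{\frac{m-1}{2}} e^{-2\tau\lambda} \int_{\partial M_\tau} \chi\, |\varphi_\lambda^\CC|^2 = \langle Q_\chi \varphi_\lambda, \varphi_\lambda \rangle + o(1).
\end{equation}
Here $Q_\chi$ is a pseudodifferential operator of order zero. Under the identification of $\partial M_\tau$ with $S^*M$, its principal symbol is $\chi$ times a positive function.

Set $u_j = \lambda_j^{-1} \log |\varphi_j^\CC|$. These functions are plurisubharmonic, and \eqref{eqn:growth} gives
\begin{equation}\label{eqn:upper}
u_j \le \sqrt\rho + o(1) \quad \text{locally uniformly in } M_{\tau_0}.
\end{equation}

\begin{Lemma}\label{lem:nohole}
If $\varphi_j$ has full support, there is no nonempty open subset of $M_{\tau_0}$ on which $u_j \le \sqrt\rho - c$ for some $c>0$ and infinitely many $j$.
\end{Lemma}

\begin{proof}
Such a set meets some $\partial M_\tau$. Apply \eqref{eqn:husimi} with a nonzero $\chi \ge 0$ supported in the intersection. The left side tends to zero along the subsequence, so a semiclassical measure vanishes on an open set.
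\end{proof}

We use the compactness theorem for subharmonic functions \cite[Theorem~4.1.9]{Hor}. On a connected open set, a sequence that is locally bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic function $u$. In the second case Hartogs' lemma holds: $\limsup \sup_K (u_j - f) \le \sup_K (u-f)$ for $K$ compact and $f$ continuous.

\begin{Lemma}\label{lem:good}
Let $\iota \colon \Omega \to M_{\tau_0}$ be the complexification of a parametrized analytic hypersurface, with $\Omega$ connected. Let $D \subset \Omega \cap \R^{m-1}$ be a closed ball.
\begin{itemize}
\item[(i)] If $\norm{\varphi_j \circ \iota}_{L^2(D)} \le e^{-c\lambda_j}$ with $c>0$, then for large $j$ the functions $u_j \circ \iota$ are bounded above by a negative constant on a fixed open subset of $\Omega$.
\item[(ii)] If the same holds with $c = c_j \to \infty$, then $u_j \circ \iota \to -\infty$ locally uniformly in $\Omega$.
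\item[(iii)] Let $m=2$, and suppose that $u_j \circ \iota \to -\infty$ locally uniformly for no sequence of eigenfunctions with $\lambda_j \to \infty$. Then the arc $H = \iota|_D$ is good and $N(\varphi_\lambda,H) = O(\lambda)$.
\end{itemize}
\end{Lemma}

\begin{proof}
On $M$ we have $|\nabla\varphi_j| \le \lambda_j^C$, so the hypothesis of (i) gives $\sup_D |\varphi_j \circ \iota| \le \lambda_j^{C} e^{-2c\lambda_j/(m+1)}$. The two constants theorem, applied in each variable in turn, and \eqref{eqn:upper} prove (i). If $c_j \to \infty$, they show that $u_j \circ \iota \to -\infty$ on an open set, and (ii) follows from the compactness theorem. In (iii), goodness follows from (ii). Moreover, every sequence $u_j \circ \iota$ has a subsequence converging in $L^1_{\mathrm{loc}}$, so the Riesz masses of $D$ are bounded. These masses are the numbers of zeros divided by $\lambda_j$.
\end{proof}

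\subsection{Anosov geodesic flows}\label{sec:anosov}

Let $M$ be a surface whose geodesic flow $G^t$ is Anosov. Then $M$ has genus at least two, and there are finitely many closed geodesics of bounded length. Closed orbits are dense, and so are the orbits homoclinic to a given closed orbit. The stable and unstable lines are transverse to the fibers of $S^*M$, and no nonzero normal Jacobi field is bounded \cite{Eb,Kl}. The weak stable and unstable bundles are $C^1$ \cite{HK}.

The linearized return map of a closed orbit $c$ has eigenvalues of modulus $e^{\pm\Lambda(c)}$, with $\Lambda(c)>0$. Here $\Lambda(c) = \int_c a$ for a H\"older function $a$ on $S^*M$, the unstable expansion rate. The following standard fact expresses that $G^t$ has no global cross-section.

\begin{Lemma}\label{lem:dense}
The numbers $\Lambda(c)$, for the closed orbits $c$ meeting a given nonempty open set, generate a dense subgroup of $\R$.
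\end{Lemma}

\begin{proof}
Suppose that they lie in $b\Z$ with $b>0$. Let $c$ be any closed orbit, and choose an orbit homoclinic to $c$ that passes through the open set. It is shadowed by closed orbits $c_k$ that make $k$ additional turns around $c$. Since $a$ is H\"older, $\Lambda(c_{k+1}) - \Lambda(c_k) \to \Lambda(c)$. Thus $\Lambda(c) \in b\Z$ for all $c$.

By Liv\v{s}ic's theorem \cite{Liv}, there is a continuous $F \colon S^*M \to \R/b\Z$ with $F \circ G^t - F = \int_0^t a \circ G^s\,ds$. So $F$ has degree $\Lambda(c)/b>0$ on every closed orbit $c$. Since the Euler characteristic of $M$ is nonzero, $H^1(S^*M;\R)$ is pulled back from $M$. Hence $F$ has opposite degrees on a closed geodesic and on its reversal, a contradiction.
\end{proof}

\subsection{Traces on Poincar\'e sections}\label{sec:traces}

Let $\Sigma$ be a smooth open arc on a surface, with arclength $s$ and a chosen side. The unit covectors over $\Sigma$ that point to the chosen side, or to the other side, form sections $\Sigma^+$ and $\Sigma^-$ of the geodesic flow. Taking the tangential component identifies each of them with
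\[
B^*\Sigma = \{(s,\sigma) : |\sigma|<1\} \subset \R^2 .
\]
A \emph{holonomy} is a local symplectic map from one such section to another, obtained by following the flow for a smoothly varying time of either sign.

In Fermi coordinates $(s,y)$, the eigenvalue equation reduces microlocally near $\Sigma^\pm$ to a first order evolution equation in $y$. Let $v^\pm$ be the trace on $\Sigma$ of the corresponding microlocal part of $\varphi_\lambda$, normalized by the flux factor $\Op_h((1-\sigma^2)^{1/4})$. The following properties hold microlocally on compact subsets of $B^*\Sigma$; see \cite{SZ} and \cite[Chapters~10 and 11]{Zw}.
\begin{itemize}
\item[(T1)] The functions $v^\pm$ are bounded in $L^2$, and
\[
v^+ + v^- = \Op_h\big((1-\sigma^2)^{1/4}\big)(\varphi_\lambda|_\Sigma) + O(h^\infty).
\]
\item[(T2)] If $\kappa$ is a holonomy between sections with traces $v_1$ and $v_2$, then $v_2 = Uv_1 + O(h^\infty)$ on the range of $\kappa$. Here $U$ is a semiclassical Fourier integral operator associated with $\kappa$, microlocally unitary up to $O(h)$.
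\item[(T3)] If $v^+ \to 0$ in $L^2$ on an open set, then the semiclassical measures of the sequence vanish on the flow-out of that set.
\end{itemize}

\section{Approximate symmetries at the Heisenberg scale}\label{sec:symmetries}

In this section $v$ denotes a bounded sequence in $L^2(\R)$ with semiclassical parameter $h \to 0$, and $B(r)$ is the disc of radius $r$ about the origin of the phase plane $\R^2$. After a microlocal cutoff, the traces above are such sequences.

\begin{Def}
A smooth local symplectic map $\kappa$ is a \emph{symmetry} of $v$ if $v = Uv + O_{L^2}(h)$ microlocally on each compact subset of its range, for a Fourier integral operator $U$ associated with $\kappa$ that is microlocally unitary up to $O(h)$.

Given sequences $v^{(1)}, v^{(2)}, \dotsc$, we call $\kappa$ a \emph{limit symmetry} if, on each compact subset of its domain, it is the $C^\infty$ limit as $n \to \infty$ of symmetries $\kappa_n$ of $v^{(n)}$.
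\end{Def}

Both classes are closed under restriction, inversion and composition. The purpose of this section is to prove that they cannot be too large.

\begin{Prop}\label{prop:symmetry}
There is an absolute constant $\theta_0>0$ with the following property. Suppose that the limit symmetries of $(v^{(n)})$ include
\begin{itemize}
\item[(i)] a smooth family $\mathsf{t}_w$, defined near a point $z_0$ for $w$ near $z_0$, with $\mathsf{t}_w(z_0) = w$ and $\mathsf{t}_{z_0} = \mathrm{id}$;
\item[(ii)] a map $A$ with $A(z_0) = z_0$ and $0 < |\tr DA(z_0) - 2| < \theta_0$.
\end{itemize}
Then, for each large $n$, the sequence $v^{(n)}$ tends to zero microlocally on a nonempty open set.
\end{Prop}

\subsection{Short words and small translations}

We first build very small translations from few letters. Shrinking elements by repeated substitution into a fixed word is an old idea; see Ghys \cite{Ghys} for diffeomorphisms, and \cite{DN} for the Solovay--Kitaev theorem. Our word is
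\[
W(A,T) = (ATA^{-1})(A^{-1}TA)\,T^{-2} .
\]
If $L \in SL_2(\R)$ has trace $2+\theta$, then $L + L^{-1} - 2I = \theta I$. So if $T$ is the translation by $b$, then $W(L,T)$ is the translation by $\theta b$. Let $b_1,b_2$ be the standard basis of $\R^2$.

\begin{Lemma}\label{lem:words}
Let $R$ exceed a sufficiently large absolute constant, and let $0<\eps_0<1$. There is $\eta = \eta(R,\eps_0)>0$ for which the following holds. Let $A,T_1,T_2$ be symplectic maps on $B(R)$ with $A(0)=0$. Write $L = DA(0)$ and $\tr L = 2+\theta$, and assume
\[
50 \le |\theta| R \le 200, \quad \norm{L^{\pm1} - I} \le 3|\theta|^{1/2}, \quad \sup\norm{D^2A} \le \eta, \quad \norm{T_i - \mathrm{id} - b_i}_{C^2} \le \eta .
\]
Then for every $k \ge 0$ and $z \in B(R/8)$ there is a word in $A^{\pm1}, T_1^{\pm1}, T_2^{\pm1}$ with at most $4^{k+1}R$ letters such that:
\begin{itemize}
\item[(a)] the word maps $z$ into $B(|\theta|^k)$, and its derivative at $z$ is within $\eps_0$ of $I$;
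\item[(b)] as the letters are applied one by one, the images of $z$ stay in the disc of radius $\max(|z|+2,300)$, and the derivatives have norm at most $2^{7k+1}$.
\end{itemize}
\end{Lemma}

\begin{proof}
In this proof $C$ and all implied constants are absolute. Consider a map $T$ on $B(R)$ with $|T(0)| \le 2$, and put
\[
X = DT(0) - I, \qquad q = \sup\norm{D^2T} + \sup\norm{D^2A} .
\]
Suppose that $\norm{X}+q$ is much smaller than $1/R$. Then $W = W(A,T)$ is defined on $B(200)$. Its eight factors keep the points in $B(300)$, and each factor has derivative of norm at most $2$. Taylor's formula and the chain rule give
\begin{align*}
W(0) &= \theta\, T(0) + O(\norm{X}+q), \\
DW(0) &= I + (LXL^{-1} + L^{-1}XL - 2X) + O(\norm{X}^2+q), \\
\norm{D^2W} &\le Cq \quad \text{on } B(200).
\end{align*}
Rescale by setting $T'(z) = \theta^{-1}W(\theta z)$ and $A'(z) = \theta^{-1}A(\theta z)$. These maps are again defined on $B(R)$, and $DA'(0) = L$. Their data satisfy
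\begin{gather*}
|T'(0) - T(0)| \le CR(\norm{X}+q), \qquad q' \le C|\theta|q, \\
\norm{X'} \le C(|\theta|^{1/2} + \norm{X})\norm{X} + Cq .
\end{gather*}
As $|\theta|$ is small, the quantity $\norm{X} + 4Cq$ is at least halved by this step. For $\eta$ small we can therefore iterate indefinitely, starting from $T = T_i$. We obtain maps $T_{i,k}$ on $B(R)$ with
\begin{equation}\label{eqn:Tik}
T_{i,k}(z) = z + b_i + O(R^2\eta), \qquad DT_{i,k}(z) = I + O(2^{-k}R\eta).
\end{equation}
The unscaled maps $S_{i,k}(z) = \theta^k T_{i,k}(\theta^{-k}z)$ satisfy $S_{i,0} = T_i$ and $S_{i,k+1} = W(A,S_{i,k})$. So $S_{i,k}$ is a word with at most $3\cdot 4^k$ letters.

Let $z \in B(R/8)$ and let $(n_1,n_2) \in \Z^2$ be a nearest lattice point. If $\eta$ is small, \eqref{eqn:Tik} shows that $T_{2,k}^{-n_2}T_{1,k}^{-n_1}$ moves $z$ into $B(1)$ in at most $R$ steps, without leaving $B(|z|+2)$. After division by $\theta$ the new point lies in $B(R/8)$ again. Doing this at the levels $0,1,\dotsc,k$ produces a word of the stated length that maps $z$ into $B(|\theta|^k)$. By \eqref{eqn:Tik}, the derivative is $I + O(R^2\eta)$ after each completed factor $S_{i,l}^{\pm1}$. This proves (a).

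An incomplete factor $S_{i,l}^{\pm1}$ consists, for each $l'<l$, of at most seven complete factors $A^{\pm1}$ or $S_{i,l'}^{\pm1}$. Each of these has derivative of norm at most $2$ and acts within $B(300|\theta|^{l'})$. This proves (b).
\end{proof}

\subsection{Transport of Husimi functions}

For $z \in \R^2$ and $S \in SL_2(\R)$, let $\psi_{z,S}$ be obtained from the Gaussian $(\pi h)^{-1/4}e^{-x^2/2h}$ by applying the metaplectic operator of $S$ and then the phase space translation by $z$. It is defined up to a phase. We omit $S$ when $S=I$, and put
\[
\hus(z,S) = |\langle v,\psi_{z,S}\rangle| .
\]
The Bargmann transform \cite[Chapter~13]{Zw} gives
\begin{equation}\label{eqn:resolution}
\langle v,f\rangle = \int_{\R^2} \langle v,\psi_z\rangle \overline{\langle f,\psi_z\rangle}\, \frac{dz}{2\pi h}, \qquad \hus(z) = |F(z)|\,e^{-|z|^2/4h},
\end{equation}
where $F$ is an entire function of $x-i\xi$ for $z=(x,\xi)$. If $\hus$ has no zero in the closed disc of radius $\sqrt{2h}$, then $\log|F|$ is harmonic there. The mean of $\log\hus$ over the boundary circle is then $\log\hus(0) - \frac12$. So in all cases
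\begin{equation}\label{eqn:dip}
\min_{|z| \le \sqrt{2h}} \hus(z) \le e^{-1/2}\,\hus(0).
\end{equation}

From now on $\eps = 1/30$.

\begin{Lemma}\label{lem:transport}
Let $\kappa$ be a symmetry of $v$ with $\norm{D\kappa^{\pm1} - I} \le \frac12$. Uniformly for $z$ in a compact subset of its domain and for $\norm{S} = O(h^{-\eps/2})$,
\[
\big|\hus(\kappa(z),D\kappa(z)S) - \hus(z,S)\big| \le Ch^{\frac12-5\eps} \sup_{|w-z|\le1}\hus(w) + Ch .
\]
\end{Lemma}

\begin{proof}
Let $\psi' = \psi_{\kappa(z),D\kappa(z)S}$. Its width is $O(h^{1/2-\eps/2})$, so up to $O(h^\infty)$ it is microlocalized within $h^{1/2-\eps}$ of $\kappa(z)$. By the definition of a symmetry, $\langle v,\psi'\rangle = \langle v,U^*\psi'\rangle + O(h)$. Locally $\kappa^{-1}$ has a generating function $\Psi(x,\xi)$, and
\[
U^*f(x) = (2\pi h)^{-1/2}\int e^{i\Psi(x,\xi)/h}\, a(x,\xi;h)\,\hat f(\xi)\,d\xi, \qquad |a| = |\partial_x\partial_\xi\Psi|^{1/2} + O(h),
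\]
where $\hat f$ is the unitary semiclassical Fourier transform. By nonstationary phase, $U^*\psi'$ is microlocalized within $Ch^{1/2-\eps}$ of $z$. So only a square of side $Ch^{1/2-\eps}$ in $(x,\xi)$ contributes.

Replace $\Psi$ by its quadratic Taylor polynomial at the center of the square, and $a$ by a constant of modulus $|\partial_x\partial_\xi\Psi|^{1/2}$ within $O(h)$ of its value there. The new operator is a unitary quantization of the affine approximation of $\kappa^{-1}$. It maps $\psi'$ to $\psi_{z,S}$, up to a phase. On the square the kernel has changed by $O(h^{-3\eps})$, which is $O(h^{1/2-4\eps})$ in Hilbert--Schmidt norm. Hence $U^*\psi' = e^{i\omega}\psi_{z,S} + f$, where $\norm{f} \le Ch^{1/2-4\eps}$ and $f$ is microlocalized within $Ch^{1/2-\eps}$ of $z$. By \eqref{eqn:resolution} and the Cauchy--Schwarz inequality,
\[
|\langle v,f\rangle| \le Ch^{-\eps}\norm{f}\sup_{|w-z|\le1}\hus(w) + O(h^\infty). \qedhere
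\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:symmetry}]
An affine change of the phase plane with positive determinant is implemented by a unitary operator, together with multiplication of $h$ by a constant. We use such changes freely.

Move $z_0$ to the origin. A matrix of trace $2+\theta$, with $\theta \ne 0$ small, is conjugate in $SL_2(\R)$ to a diagonal matrix or a rotation. So we may assume that $L = DA(0)$ satisfies $\norm{L^{\pm1}-I} \le 2|\theta|^{1/2}$. Put $R = 100/|\theta|$. As $r \to 0$,
\[
r^{-1}A(rz) \to Lz, \qquad r^{-1}\mathsf{t}_{rb_i}(rz) \to z+b_i \quad \text{in } C^2(B(2R)).
\]
Fix a small $r$ and dilate the plane accordingly. Then fix a large $n$, and approximate these three maps by symmetries of $v = v^{(n)}$. Since $L-I$ is invertible, the approximation of $A$ has a fixed point near the origin, which we take as the new origin. We have now obtained symmetries $A,T_1,T_2$ of $v$ that satisfy the hypotheses of Lemma~\ref{lem:words}, for any $\eps_0$ chosen in advance. They do not depend on $h$.

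Let $k$ be the least integer with $|\theta|^k \le h$. If $\theta_0$ is small enough, then $2^{7k} = O(h^{-\eps/2})$, and the words of Lemma~\ref{lem:words} have $O(h^{-\eps})$ letters. Set
\[
m_i = \sup_{B(iR/16)} \hus, \qquad i=1,2,3 .
\]
Let $i \le 2$ and $z \in B(iR/16)$. Apply Lemma~\ref{lem:transport} to each letter of the word attached to $z$; this is allowed by part (b) of Lemma~\ref{lem:words}. We obtain $z'$ and $S$, with $|z'| \le h$ and $\norm{S-I} \le \eps_0$, such that
\[
|\hus(z) - \hus(z',S)| \le Ch^{\frac12-6\eps}m_{i+1} + Ch^{1-\eps}.
\]
Next use \eqref{eqn:resolution} with $f = \psi_{z',S} - \psi_0$, the phase being chosen smoothly in $(z',S)$. With an absolute constant $C_0$,
\[
|\hus(z',S) - \hus(0)| \le C_0(\eps_0 + h^{1/2})\,m_i + O(h^\infty).
\]
Take $\eps_0 = 1/(200C_0)$. For small $h$, the oscillation of $\hus$ on $B(iR/16)$ is then at most
\[
\delta_i = \tfrac{1}{50}m_i + Ch^{0.3}m_{i+1} + Ch^{0.9}.
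\]
By \eqref{eqn:dip} we have $(1-e^{-1/2})\hus(0) \le \delta_i$. Hence $m_i \le \hus(0) + \delta_i \le 4\delta_i$, and so
\[
m_i \le Ch^{0.3}m_{i+1} + Ch^{0.9}, \qquad i=1,2.
\]
Since $m_3 \le \norm{v} \le C$, it follows that $m_1 \le Ch^{0.6}$. Therefore
\[
\int_{B(R/16)} \hus(z)^2\,\frac{dz}{2\pi h} \le Ch^{0.2} \to 0,
\]
and $v$ tends to zero microlocally on $B(R/16)$.
\end{proof}

\section{Proof of main results}

In each proof we assume that the restrictions are too small and find an open subset of $S^*M$ that carries no mass. For a curved hypersurface this set comes from a maximum principle in the Grauert tube. For a long geodesic it comes from Proposition~\ref{prop:symmetry}, applied to the reflections in two nearly parallel strands. Theorem~\ref{thm:main} then follows by combining the two cases.

\subsection{Proof of Theorem~\ref{thm:curved}}

We call a smooth complex hypersurface $X = \{f=0\}$ of $M_{\tau_0}$ \emph{transverse} at $z$ if
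\[
g^{kl}(z)\,\partial_k\rho(z)\,\partial_l f(z) \ne 0 .
\]
Such a point is not real. The next proposition spreads exponential smallness from $X$ to an open subset of the tube. Its proof combines a Holmgren type choice of weight with rescaling at a maximum point, as in Wiman--Valiron theory.

\begin{Prop}\label{prop:hole}
Let $\varphi_j$ be any sequence of eigenfunctions with $\lambda_j \to \infty$, and let $X$ be transverse at $z_0$. Suppose that $u_j \le \sqrt\rho - c$ on a neighborhood of $z_0$ in $X$, with $c>0$. Then there is $c'>0$ such that $u_j \le \sqrt\rho - c'$ on a neighborhood of $z_0$ in $M_{\tau_0}$, for all large $j$.
\end{Prop}

\begin{proof}
Choose holomorphic coordinates with $z_0=0$ and $X = \{z_m=0\}$, and let $\zeta_0 = 2\partial\sqrt\rho(0)$. By \eqref{eqn:eikonal} and transversality, the polynomial $t \mapsto p(0,\zeta_0 + t\,dz_m)$ has a simple root at $t=0$. Choose $a>0$ so that it has no other root with $|t| \le a$. Put
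\[
\Phi_0(z) = \sqrt\rho(z) + |z|^2, \qquad \Phi(z) = \Phi_0(z) + a|z_m| .
\]
Let $K = \{|z| \le r\}$ be so small that it avoids $M$ and the hypothesis holds on $X \cap K$. By Rouch\'e's theorem we may also assume that, for all $z \in K$, the polynomial
\begin{equation}\label{eqn:roots}
P_z(t) = p\big(z,\,2\partial\Phi_0(z) + t\,dz_m\big)
\end{equation}
has exactly one root in $|t| \le a$, counted with multiplicity, and that this root satisfies $|t|<a$.

Let $b = \min(c,r^2)$ and $\mu_j = \max_K(u_j - \Phi)$. It is enough to prove $\limsup \mu_j \le -b$, because $\Phi - \sqrt\rho$ is continuous and vanishes at the origin. Suppose instead that $\mu_j \ge -b+\delta$ along a subsequence, with $\delta>0$, and let the maximum be attained at $z^j$. By \eqref{eqn:upper} we have $|z^j|^2 \le r^2 - \delta + o(1)$. So we may assume that $z^j$ converges to an interior point $z^*$ of $K$. With $h_j = \lambda_j^{-1}$, define
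\[
U_j(w) = \frac{\varphi_j^\CC(z^j + h_jw)}{\varphi_j^\CC(z^j)} .
\]
The maximum property says that
\begin{equation}\label{eqn:maxbound}
\log|U_j(w)| \le \frac{\Phi(z^j + h_jw) - \Phi(z^j)}{h_j} .
\end{equation}
Since $\Phi$ is Lipschitz, a subsequence of $U_j$ converges locally uniformly on $\CC^m$ to an entire function $U$ with $U(0)=1$. The complexified eigenvalue equation gives $p(z^*,\partial_w)U=0$. Write $\zeta = 2\partial\Phi_0(z^*)$. After passing to a further subsequence, there are two cases.

Suppose first that $|z^j_m|/h_j \to \infty$ and $\overline{z^j_m}/|z^j_m| \to \omega$. The right side of \eqref{eqn:maxbound} tends to $\Rep(\zeta\cdot w + a\omega w_m)$. Liouville's theorem gives $U(w) = e^{\zeta\cdot w + a\omega w_m}$, so $P_{z^*}(a\omega)=0$. This is impossible because $|\omega|=1$.

Suppose next that $z^j_m/h_j$ has a finite limit $w^*$. From \eqref{eqn:maxbound} we get $|e^{-\zeta\cdot w}U(w)| \le e^{a|w_m|}$. Liouville's theorem in the first $m-1$ variables gives
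\[
U(w) = e^{\zeta\cdot w}V(w_m), \qquad P_{z^*}(\partial)V = 0, \qquad |V(w_m)| \le e^{a|w_m|} .
\]
The polynomial $P_{z^*}$ has degree one or two, and its second root, if there is one, has modulus greater than $a$. The growth bound excludes the exponential belonging to that root. So $V$ is a single exponential, and $U$ has no zeros. On the other hand, for $w^j = (0,\dotsc,0,-z^j_m/h_j)$ the point $z^j + h_jw^j$ lies on $X$, where $u_j - \Phi \le -c$. Consequently
\[
\log|U_j(w^j)| \le \frac{-c-\mu_j}{h_j} + O(1) \le -\frac{\delta}{h_j} + O(1).
\]
Thus $U(0,\dotsc,0,-w^*)=0$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:transverse}
In the setting of Theorem~\ref{thm:curved}, the immersion $\iota$ is transverse on a dense open subset of $\Omega$.
\end{Lemma}

\begin{proof}
Transversality means that the vectors $\partial_1\iota,\dotsc,\partial_{m-1}\iota$ and $g^{kl}\partial_k\rho\,\partial_l$ are linearly independent. This is the nonvanishing of a real analytic determinant on the connected set $\Omega$. So it suffices to find one transverse point.

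Take a point of $H$ and a tangent vector $e$ with $\mathrm{II}(e,e) \ne 0$. In suitable normal coordinates $z=(z',z_m)$ at that point,
\[
g^{kl} = \delta^{kl} + O(|z|^2), \qquad \rho = |\Imp z|^2 + O(|z|^4), \qquad f = z_m - \tfrac12\mathrm{II}(z',z') + O(|z'|^3),
\]
where $f$ defines the complexified hypersurface. At its point with $z' = ite$, for small real $t$, we have $\Imp z_m = O(t^3)$. So $\partial\rho = (-ite,0) + O(t^3)$ and $\partial f = (-it\,\mathrm{II}(e,\cdot) + O(t^2),\,1)$. Therefore
\[
g^{kl}\,\partial_k\rho\,\partial_l f = -t^2\,\mathrm{II}(e,e) + O(t^3),
\]
which is nonzero for small $t \ne 0$.
\end{proof}

Suppose that $u_j\circ\iota$ does not converge to $\sqrt\rho\circ\iota$ in $L^1_{\mathrm{loc}}(\Omega)$. Then a subsequence either tends to $-\infty$ locally uniformly or converges to a plurisubharmonic function $u \le \sqrt\rho\circ\iota$ with strict inequality somewhere. In both cases, by upper semicontinuity and Hartogs' lemma, there are $c>0$ and a ball in $\Omega$ on which $u_j\circ\iota \le \sqrt\rho\circ\iota - c$ along a subsequence. By Lemma~\ref{lem:transverse} the ball contains a transverse point. Proposition~\ref{prop:hole} now contradicts Lemma~\ref{lem:nohole}.

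This proves the first limit in \eqref{eqn:limit}. The second follows from the Poincar\'e--Lelong formula. The lower bound $e^{-o(\lambda_j)}$ follows from Lemma~\ref{lem:good}(i), since $\sqrt\rho \ge 0$.

Finally let $m=2$, and let $\iota$ extend the arclength parametrization of $H$. Near the real axis, $\sqrt\rho(\iota(s+it)) = |t|\,k(s,t)$ with $k$ real analytic and $k(s,0)=1$. The limit measure $\frac{1}{2\pi}(\partial_s^2+\partial_t^2)(|t|k)$ is therefore $\pi^{-1}ds$ on the real axis plus a locally bounded density. It gives mass $|H|/\pi$ to the compact set $[0,|H|]$. On an Anosov surface this applies to every sequence, by \cite{DJN}, and \eqref{eqn:count} follows. \qed

\subsection{Proof of Theorem~\ref{thm:geodesic}}\label{sec:proofgeodesic}

Suppose that the theorem is false. Then for each $n$ there is a geodesic segment $\gamma_n \colon [-n,n] \to M$ that lies on no closed geodesic of length at most $2n$, and a sequence of eigenfunctions, depending on $n$, with
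\begin{equation}\label{eqn:small}
\norm{\varphi_\lambda}_{L^2(\gamma_n)} \le h, \qquad h \to 0 .
\end{equation}

We first find two nearly parallel strands. By compactness of $S^*M$, after passing to a subsequence in $n$, there are distinct integers $t_n,t_n' \in [-n/2,n/2]$ for which $\dot\gamma_n(t_n)$ and $\dot\gamma_n(t_n')$ have a common limit. Lift $\alpha_n(s) = \gamma_n(t_n+s)$ and $\beta_n(s) = \gamma_n(t_n'+s)$ to the universal cover so that both converge to one geodesic $\alpha$. The two lifts are distinct geodesics, since otherwise $\gamma_n$ would be periodic with period at most $2n$.

In Fermi coordinates along $\alpha_n$, over any fixed interval, $\beta_n$ is a graph
\[
y = \delta_nJ_n(s), \qquad |J_n(0)| + |J_n'(0)| = 1, \qquad 0<\delta_n \to 0 .
\]
Linearizing the geodesic equation shows that a subsequence of $J_n$ converges in $C^\infty_{\mathrm{loc}}(\R)$ to a nonzero Jacobi field $J$ along $\alpha$. Since $J$ is unbounded, we may shift $s$ so that $J'(0) \ne 0$.

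Let $v^{(n)}$ be the trace $v^+$ of the $n$th sequence on the short arc $\alpha_n((-s_0,s_0))$. All these traces live on the same rectangle $\{|s|<s_0,\ |\sigma|<1\}$, which we also identify with the section $\Sigma^+$ over the projection of $\alpha((-s_0,s_0))$ to $M$. By (T2), every holonomy from $\Sigma^+$ to itself is a limit symmetry of $(v^{(n)})$. The assumption \eqref{eqn:small} provides more.

\begin{Lemma}\label{lem:flow}
The local flow of the vector field
\[
Y = \frac{\sigma J(s)}{\sqrt{1-\sigma^2}}\,\partial_s + J'(s)\sqrt{1-\sigma^2}\,\partial_\sigma
\]
consists of limit symmetries.
\end{Lemma}

\begin{proof}
Let $\kappa_n^\pm$ be the short holonomy from the section of sign $\pm$ over $\alpha_n$ to the section of the same sign over $\beta_n$. For large $n$ it is defined on any given compact part of the rectangle. By \eqref{eqn:small} and (T1), we have $v^- = -v^+ + O(h)$ on both arcs. Together with (T2), this shows that $(\kappa_n^-)^{-1}\kappa_n^+$ is a symmetry of $v^{(n)}$.

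To compute this map we may use $s$ as the coordinate on $\beta_n$. The metric is $dy^2 + (1+O(y^2))\,ds^2$. Consider the geodesic through $(s,0)$ with covector $(\sigma,\nu)$, where $\nu = \pm\sqrt{1-\sigma^2}$. It meets $\beta_n$ at the parameter $s + \delta_nJ_n\sigma/\nu + O(\delta_n^2)$, and its tangential momentum there is $\sigma + \delta_nJ_n'\nu + O(\delta_n^2)$. So $\kappa_n^\pm = \mathrm{id} \pm \delta_nY + o(\delta_n)$, and
\[
(\kappa_n^-)^{-1}\kappa_n^+ = \mathrm{id} + 2\delta_nY + o(\delta_n) \quad \text{in } C^\infty_{\mathrm{loc}} .
\]
Its iterate of order $\lfloor t/2\delta_n\rfloor$ is a symmetry of $v^{(n)}$, because that order does not depend on $h$. These iterates converge to $\exp(tY)$ in $C^\infty_{\mathrm{loc}}$.
\end{proof}

At $(0,0)$ the field $Y = J'(0)\partial_\sigma$ is tangent to the fiber of $S^*M$, so it is transverse to the stable and unstable lines of the section. Hence there is a nearby periodic point $z_0$, with return map $P$, such that $Y(z_0)$ is not an eigenvector of $DP(z_0)$. The limit symmetries
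\[
\exp(t_1Y)\circ P\circ\exp(t_2Y)\circ P^{-1}
\]
move $z_0$ in two independent directions. Parametrizing them by the image $w$ of $z_0$, we obtain a family $\mathsf{t}_w$ as in Proposition~\ref{prop:symmetry}(i), for $w$ in a disc $D$ about $z_0$.

Let $G \subset SL_2(\R)$ be the group of derivatives at $z_0$ of the limit symmetries fixing $z_0$. The next lemma supplies hypothesis (ii).

\begin{Lemma}\label{lem:trace}
The group $G$ has elements whose trace is different from $2$ and arbitrarily close to $2$.
\end{Lemma}

\begin{proof}
Let $G_1$ be the path component of the identity in $G$. It is a normal subgroup. If some element of $G_1$ has trace different from $2$, the intermediate value theorem finishes the proof. So assume that all elements of $G_1$ are unipotent.

For a holonomy $\kappa$ and a point $w \in D$ with $\kappa(w) \in D$, put
\[
E(\kappa,w) = D\big(\mathsf{t}_{\kappa(w)}^{-1}\circ\kappa\circ\mathsf{t}_w\big)(z_0) \in G .
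\]
This matrix is continuous in $w$. For a periodic point $w \in D$, let $P_w$ be the holonomy once around its orbit. Then $E(P_w,w)$ is conjugate to $DP_w(w)$. We claim that the matrices $E(P_w,w)$ have a common eigenline.

Suppose that $G_1 \ne \{I\}$. The product of two nontrivial unipotent matrices with different eigenlines has trace different from $2$. So $G_1$ has a unique common eigenline. It is preserved by $G$ because $G_1$ is normal, and the claim follows.

Suppose that $G_1 = \{I\}$. Then $E(\kappa,\cdot)$ is locally constant. Let $e(w) \in \R P^1$ be the stable line of the section at $w$, pulled back by $D\mathsf{t}_w(z_0)$. By Section~\ref{sec:anosov}, the map $e \colon D \to \R P^1$ is $C^1$. Let $w$ be periodic, and let $DP_w(w)$ have eigenvalues $\mu^{\pm1}$ with $|\mu|>1$. For $w'$ near $w$,
\[
e(P_w(w')) = E(P_w,w)\,e(w') .
\]
The projective action of $E(P_w,w)$ has derivative $\mu^2$ at $e(w)$. Differentiating at $w'=w$ gives
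\[
de(w)\circ DP_w(w) = \mu^2\,de(w).
\]
Since $\mu^2$ is not an eigenvalue of $DP_w(w)$, we get $de(w)=0$. Periodic points are dense, so $e$ is constant on $D$. Its value is the required eigenline.

Now consider the group generated by the matrices $E(P_w,w)$. The logarithm of the modulus of the eigenvalue on the common line is a homomorphism from this group to $\R$. Its image contains $\Lambda(c)$ for every closed orbit $c$ through $D$, so it is dense by Lemma~\ref{lem:dense}. Squaring to remove signs, we find elements of $G$ with eigenvalues $e^{\pm t}$ and $t \ne 0$ arbitrarily small.
\end{proof}

By Proposition~\ref{prop:symmetry}, for some $n$ the sequence $v^{(n)}$ tends to zero microlocally on an open set. By (T3), the $n$th sequence of eigenfunctions does not have full support. This contradicts \cite{DJN}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\ecal$ be the finite set of closed geodesics of length at most $\ell_0$, with $\ell_0$ as in Theorem~\ref{thm:geodesic}. Let $H$ be an analytic arc that lies on none of them, and let $\iota$ be the holomorphic extension of its parametrization. By Lemma~\ref{lem:good}(iii), we only need to exclude that $u_j\circ\iota \to -\infty$ locally uniformly.

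If $H$ is not a geodesic, this is excluded by Theorem~\ref{thm:curved}. If $H$ is a geodesic, then $\iota$ extends to a strip around the whole real axis, and we take this strip as $\Omega$. Convergence to $-\infty$ on $[0,\ell_0]$ would contradict Theorem~\ref{thm:geodesic}. This proves the first assertion.

Now let $M = \Gamma\backslash\mathbb{H}^2$ and let $H$ be a geodesic arc. Let $\mathsf{r}$ be the reflection in a lift $\tilde H$ of the complete geodesic, and let $\Gamma'$ be the group generated by $\Gamma$ and $\mathsf{r}$.

Suppose that $\Gamma'$ is discrete. The functions on $\mathbb{H}^2$ that transform under $\Gamma'$ by the orientation character form an infinite dimensional subspace of $L^2(M)$ that reduces $\Delta$. The eigenfunctions in it are odd under $\mathsf{r}$, so they vanish on $\tilde H$. Hence a mirror lies in nodal sets of arbitrarily large frequency. In particular, by the first assertion, the mirrors are finitely many closed geodesics.

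Suppose that $\Gamma'$ is not discrete. The Lie algebra of its closure is nonzero and invariant under the Zariski dense group $\Gamma$. So the orientation preserving subgroup $\Gamma'_+$ is dense in $PSL_2(\R)$. Assume, for a contradiction, that $u_j\circ\iota \to -\infty$ locally uniformly.

Lift $\varphi_j$ to $\mathbb{H}^2$ and put $F_j = \varphi_j + \varphi_j\circ\mathsf{r}$. The Cauchy data of $F_j$ on $\tilde H$ are $(2\varphi_j,0)$. They are $O(e^{-N\lambda_j})$, for every $N$, on a fixed complex neighborhood of a point. Apply the Cauchy--Kovalevskaya theorem to the harmonic function $e^{\lambda_jt}F_j$ on $\mathbb{H}^2\times\R$. It gives the same bound for $F_j^\CC$ on a fixed open subset of the Grauert tube of $\mathbb{H}^2$. By \eqref{eqn:growth} and the compactness theorem, the bound then holds on every compact subset of the tube. Hence, for each fixed $\gamma \in \Gamma'_+$,
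\[
\varphi_j\circ\gamma = \varphi_j + O(h_j^\infty) \quad \text{in } C^\infty_{\mathrm{loc}}(\mathbb{H}^2).
\]

Fix a short arc $\Sigma \subset \mathbb{H}^2$ and let $v$ be the trace $v^+$ of $\varphi_j$. Regard $\Sigma^+$ as an open subset of the space of oriented geodesics, on which $PSL_2(\R)$ acts. An element $\gamma \in \Gamma'_+$ carries the trace on $\Sigma$ to the trace on $\gamma\Sigma$, up to $O(h_j^\infty)$. Composing with the holonomy back to $\Sigma$ and using (T2), we see that $\gamma$ acts on $\Sigma^+$ as a symmetry of $v$. By density, all elements of $PSL_2(\R)$ near the identity act as limit symmetries of the constant family $v^{(n)}=v$.

This action is transitive, so Proposition~\ref{prop:symmetry}(i) holds at any $z_0 \in \Sigma^+$. The translation by a small length $t \ne 0$ along the geodesic $z_0$ fixes $z_0$, and its derivative has eigenvalues $e^{\pm t}$. So (ii) holds as well. By Proposition~\ref{prop:symmetry} and (T3), the sequence $\varphi_j$ does not have full support, contradicting \cite{DJ}. Lemma~\ref{lem:good}(iii) therefore applies to every geodesic arc that does not lie on a mirror. \qed

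\end{document}
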